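\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\res}{res}

\begin{document}
\title{Integrable Hamiltonian perturbations at all orders of approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study integrable Hamiltonian perturbations of a diagonalizable, genuinely nonlinear Hamiltonian system of hydrodynamic type with $n$ components. We prove that they are quasi-trivial to all orders. Those with non-vanishing second order dispersion exist for every such system, and are classified by $n$ infinite sequences of arbitrary functions of one variable. At vanishing dispersion we construct a counterexample to a conjecture of Dubrovin, Liu, Yang and Zhang.
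\end{abstract}

\section{Introduction}
Let $v=(v^1,\dots,v^n)$ be complex coordinates and $(\eta^{\alpha\beta})$ a constant non-degenerate symmetric matrix. A holomorphic function $h_0(v)$ defines a Hamiltonian system of hydrodynamic type
\begin{equation}\label{hydro}
\p_t v^\alpha=\eta^{\alpha\beta}\p_x\frac{\delta H_0}{\delta v^\beta},\qquad H_0=\int h_0(v)\,dx .
\end{equation}
Repeated Greek indices are summed, Latin ones are not. By Tsarev's theory~\cite{Ts}, the system is integrable when it admits Riemann invariants $R_1,\dots,R_n$, in which it reads $\p_tR_i=\lambda_i(R)\,\p_xR_i$. We write $\p_i=\p/\p R_i$, $\lambda_{i,j}=\p_j\lambda_i$ and $\eta_i=\eta_{\alpha\beta}\,\p_iv^\alpha\p_iv^\beta$.

\medskip
\noindent{\bf Basic assumption:} we work on a polydisc $U$ with centre $R=0$ in the Riemann invariants, on which the functions $\lambda_i-\lambda_j$ $(i\ne j)$ and $\lambda_{i,i}$ have no zeros.
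\medskip

Then the vectors $\p_i$ are orthogonal and the $\eta_i$ have no zeros. Denote by $\Gamma_i\subset U$ the $i$-th coordinate axis. A \emph{Hamiltonian perturbation} of~\eqref{hydro} is a series $H=\sum_{k\ge0}\e^kH_k$ of local functionals, where the density of $H_k$ is a differential polynomial of degree $k$ with coefficients holomorphic on~$U$. Here $\deg\p_x^mv^\alpha=m$. The Poisson bracket is
\[
\{F,G\}=\int\frac{\delta F}{\delta v^\alpha}\,\eta^{\alpha\beta}\p_x\frac{\delta G}{\delta v^\beta}\,dx .
\]
We call $H$ \emph{$O(\e^N)$-integrable} if every conservation law $\int f(v)\,dx$ of~\eqref{hydro} is the leading term of a series $F$ of the same kind with $\{H,F\}=O(\e^{N+1})$. For $N=\infty$ we call it \emph{integrable}. Two perturbations are \emph{equivalent} if they are related by a canonical Miura-type transformation
\begin{equation}\label{can}
F\mapsto F+\e\{F,K\}+\frac{\e^2}{2!}\{\{F,K\},K\}+\cdots,\qquad K=\sum_{j\ge0}\e^jK_j,\quad\deg K_j=j .
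\end{equation}
A perturbation equivalent to $H_0$ is \emph{trivial}. It is \emph{quasi-trivial} if it is obtained from $H_0$ by~\eqref{can} with negative powers of the $\p_xR_i$ allowed in the densities of the~$K_j$.

The first two orders were settled by D.~Yang~\cite{Y}. He proved that $H$ is $O(\e)$-integrable iff $H_1=\{H_0,K_0\}$ for some $K_0$, so that $H_1$ can be removed. If $H_1=0$, then $H$ is $O(\e^2)$-integrable iff
\begin{equation}\label{yang}
H_2=\{H_0,K_1\},\qquad K_1=\int\sum_i\bigl(C_i(R_i)\log\p_xR_i+\phi_i(R)\bigr)\,\p_xR_i\,dx
\end{equation}
for some functions $C_i,\phi_i$. An integration by parts removes the logarithm. Thus integrability and quasi-triviality coincide at the second order. Our first result extends one of these implications to all orders. The other one does not extend, see Section~\ref{sect4}.

\begin{thm}\label{thmA}
For every $N\le\infty$, an $O(\e^N)$-integrable perturbation is quasi-trivial modulo $\e^{N+1}$. A single transformation sends all conservation laws of~\eqref{hydro} to their extensions.
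\end{thm}

Our main result describes all integrable perturbations for which the $C_i$ have no zeros. The flow of $H$, linearized at a constant state $v$, is $\p_x\circ S(v,\e\p_x)$, where
\[
S^\alpha_\beta(v,p)=\eta^{\alpha\gamma}\sum_{k\ge0}p^k\frac{\p}{\p(\p_x^kv^\beta)}\frac{\delta H_k}{\delta v^\gamma}.
\]
The eigenvalues of $S$ are the \emph{dispersion relations}
\[
\Lambda_i(R,p)=\lambda_i(R)+\sum_{k\ge2}\Lambda_{i,k}(R)\,p^k .
\]
They are even in $p$, because $S(v,-p)$ is the $\eta$-transpose of $S(v,p)$. They depend only on the equivalence class of $H$, because \eqref{can} conjugates $S$; these are the Miura invariants of~\cite{AL}. Formula~\eqref{yang} gives $\Lambda_{i,2}=2C_i\lambda_{i,i}/\eta_i$. Put
\[
\Delta=\{2\}\cup\{4,8,12,16,\dots\}.
\]

\begin{thm}\label{thmB}
{\rm Part I.} Let $\sigma_{i,k}$ $(1\le i\le n$, $k\in\Delta)$ be arbitrary holomorphic functions on $\Gamma_i$ such that the $\sigma_{i,2}$ have no zeros. Then \eqref{hydro} has an integrable Hamiltonian perturbation with
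\begin{equation}\label{data}
\Lambda_{i,k}|_{\Gamma_i}=\sigma_{i,k},\qquad 1\le i\le n,\quad k\in\Delta .
\end{equation}
It is unique up to equivalence, and it can be chosen even in $\e$.

{\rm Part II.} Let $H_0+\e H_1+\e^2H_2$ be $O(\e^2)$-integrable. If each $C_i$ either has no zeros or vanishes identically, then it extends to an integrable perturbation.
\end{thm}

The hypothesis of Part II holds near a generic point. So near such a point the second order conditions of~\cite{Y} are the only conditions that integrability to all orders imposes on $H_1$ and~$H_2$. In Part I, on the other hand, the hypothesis on $\sigma_{i,2}$ cannot be dropped.

\begin{thm}\label{thmC}
Let $n=1$, $\eta=1$, $v=u$. For every integer $q\ge9$ there is a non-trivial integrable perturbation
\[
H=\int\Bigl(\frac{u^3}6+\e^{2q}u_{xx}^q\Bigr)dx+O(\e^{4q})
\]
with $\Lambda(u,p)=u$ and $\p H/\p u=\int\frac12u^2dx$.
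\end{thm}

The last identity means that the hierarchy is tau-symmetric \cite[Remark~3.3]{BR}. Dubrovin, Liu, Yang and Zhang conjectured that a tau-symmetric perturbation with no $u_x^2$ term is trivial (\cite[Conjecture~6.1]{DLYZ}, restated as \cite[Conjecture~3.7(2)]{BR}). Theorem~\ref{thmC} disproves this. We do not classify the perturbations for which some $C_i$ has zeros.

Quasi-triviality to all orders was known for $n=1$~\cite{LZ} and for bihamiltonian perturbations~\cite{DLZ}, and Dubrovin~\cite{Du2} asked for an extension to the Hamiltonian case. Bihamiltonian perturbations are classified by $n$ central invariants~\cite{DLZ,CPS}. For $n=1$, low orders were computed in~\cite{Du1,DGK}, and families with a tau-structure were constructed in~\cite{DLYZ,YZ,BR}. The scalar tau-symmetric case with non-zero dispersion, where the parameters are constants, was recently completed by Hern\'andez Iglesias~\cite{HI}, who defers zero dispersion to a later paper. Infinitely many functional parameters, and classification by dispersion relations, were conjectured for scalar equations (see \cite{ALM} and \cite[Table~1]{AL}), and the latter was suggested for systems in~\cite{AL}. Theorem~\ref{thmB} establishes this picture for Hamiltonian perturbations, with arbitrary $n$ and without a second Poisson bracket or a tau-structure.

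Section~\ref{sect2} collects facts about conservation laws. Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{sect3}. Section~\ref{sect4} contains two scalar examples, the second of which proves Theorem~\ref{thmC}.

\section{Preliminaries}\label{sect2}
From now on we usually omit $dx$ and put $\e=1$, since the degree records the power of~$\e$. Write $R_i^{(m)}=\p_x^mR_i$. Let $\OO$ be the ring of holomorphic functions on $U$, let $\A=\OO[R_i^{(m)}:m\ge1]$, and let $\F_k$ be the space of local functionals of degree $k$. An object is \emph{formal} if its coefficients lie in $\hO=\C[[R]]$ instead of $\OO$. This section applies to formal objects as well. So does~\eqref{yang}, whose proof in~\cite{Y} uses only differential algebra and the Poincar\'e lemma.

Let $\g\subset\OO$ be the space of conserved densities of~\eqref{hydro}. The flow of $f\in\g$ is a derivation $D_f$ with $D_fR_i=\mu_i^fR_i'$, where $\mu_i^f$ are the eigenvalues of the Hessian of $f$. These flows commute, and $D_fG=\{G,\int f\}$. Put $D=D_{h_0}$. We use the following result of Tsarev~\cite{Ts}: the tuples $(\mu_i^f)$ are exactly the solutions of the compatible system
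\begin{equation}\label{tsarev}
\p_j\mu_i=\frac{\lambda_{i,j}}{\lambda_i-\lambda_j}(\mu_i-\mu_j),\qquad i\ne j .
\end{equation}
By Darboux's theorem, a solution is specified by prescribing each $\mu_i$ arbitrarily on the $i$-th coordinate line through a given point. As the system is linear, successive approximations converge on all of $U$, holomorphically in parameters.

Put $\theta_{i,m}(f)=\p_i^m\mu_i^f$ for $m\ge0$. At any point, finitely many of the $\theta_{i,m}(f)$ can be given arbitrary values. By~\eqref{tsarev}, for $j\neq i$ the derivative $\p_j\theta_{i,m}$ is an $\OO$-linear combination of $\theta_{i,0},\dots,\theta_{i,m},\theta_{j,0}$.

\begin{dfn}
A density is \emph{local in $f$} if it is a finite sum $\sum P_{i,m}\theta_{i,m}(f)$ with $P_{i,m}$ independent of $f$. A functional is local in $f$ if it has such a density.
\end{dfn}

A monomial in the $R_i^{(m)}$, $m\ge1$, is \emph{pure} if it involves only one index $i$, and \emph{mixed} otherwise. Its \emph{length} is its number of factors. Let $\p^{[i]}$ be the $\OO$-linear derivation that sends $R_i^{(m)}$ to $R_i^{(m+1)}$ and kills the other generators. Then $\p_x=\sum_i\p^{[i]}$ plus terms that raise the length, and $\sum_i\p^{[i]}$ is injective in positive degree. In each degree $k\ge2$ choose monomials forming a basis of its cokernel. For the pure ones take those in which the highest derivative occurs at least twice. By induction on the length, every element of $\F_k$ has a unique \emph{reduced} density, an $\OO$-linear combination of the chosen monomials. Its coefficients are obtained from those of any density by differential operators.

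We also use the Gelfand--Dickey symbols. Polynomials with $\ell_i$ factors of index $i$ are identified with polynomials in $n$ groups of $\ell_1,\dots,\ell_n$ variables, symmetric in each group. Under this identification $\p^{[i]}$ is multiplication by the sum of the variables of the $i$-th group.

\begin{lem}\label{left}
The map $D:\F_k\to\F_{k+1}$ is injective for $k\ge1$. For $k\ge2$ it has a left inverse $L$, which acts on the coefficients of reduced densities as a differential operator with coefficients in $\OO$.
\end{lem}
\begin{proof}
For $k=1$ use $D\int\sum_ip_iR_i'=\int\sum_{i<j}(\lambda_i-\lambda_j)(\p_ip_j-\p_jp_i)R_i'R_j'$.

Let $k\ge2$. We recover $G\in\F_k$ from $DG$. Setting $R_j^{(m)}=0$ for $j\ne i$, $m\ge1$, commutes with $\p_x$ and $D$, so the pure part of index $i$ is a scalar problem with parameters. As in~\cite{LZ}, order the monomials lexicographically, highest derivatives first. If $M$ has degree $k$ and $\ell$ factors of order at least two, then
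\begin{equation}\label{triang}
D(\phi M)-\p_x(\lambda_i\phi M)=\phi\,\bigl((k+\ell-1)\lambda_{i,i}R_i'M+\text{lower monomials}\bigr),\qquad\phi\in\OO .
\end{equation}
If $M$ is reduced then so is $R_i'M$, and reduction replaces a non-reduced monomial by lower ones. The pure part of $G$ is therefore found from a triangular system with invertible diagonal.

After subtracting it we may assume that $G$ is mixed. The operator $D$ does not lower the length, and its length-preserving part is $\sum_i\lambda_i\p^{[i]}$. On mixed symbols modulo $\sum_i\p^{[i]}$, this is multiplication by a linear form with an invertible coefficient $\lambda_i-\lambda_j$. Division by this form recovers the terms of $G$ in order of increasing length.
\end{proof}

\begin{lem}\label{ext}
Let $H$ be $O(\e^N)$-integrable with $H_1=0$. Modulo $\e^{N+1}$, the extensions $F_f=\sum_k\e^kF_{f,k}$ of the $\int f$ are unique and commute pairwise. Moreover $F_{f,1}=0$, and $F_{f,k}$ is local in $f$ for $k\ge2$. If $H$ is holomorphic, then every formal extension is holomorphic.
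\end{lem}
\begin{proof}
We have $DF_{f,k}=D_fH_k+\sum_{0<j<k}\{H_j,F_{f,k-j}\}$, so Lemma~\ref{left} gives everything except commutativity. The bracket $\{F_f,F_g\}$ commutes with $H$. Its first non-zero term would have positive degree and be killed by $D$, which is impossible.
\end{proof}

Call $H$ \emph{prepared} if $H_1=0$ and \eqref{yang} holds with all $\phi_i=0$. Every integrable perturbation is equivalent to a prepared one, and for a prepared one
\begin{equation}\label{F2}
F_{f,2}=\Bigl\{\int f,K_1\Bigr\}=-\int\sum_iC_i(R_i)\,(\p_x\mu_i^f)\,R_i' .
\end{equation}
Let $\G$ be the group of transformations~\eqref{can} with $K_0=K_1=0$. The $\G$-orbit of a prepared $H$ contains exactly one element with $LH_k=0$ for all $k\ge3$, its \emph{normal form}. Indeed, if $K_{k-1}$ is the first non-zero term of $K$, then the first change in $H$ is $H_k\mapsto H_k-DK_{k-1}$, which subtracts $K_{k-1}$ from $LH_k$. Passing to the prepared form and to the normal form preserves evenness.

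\section{Proofs of Theorems~\ref{thmA} and~\ref{thmB}}\label{sect3}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $\A'=\A[1/R_1',\dots,1/R_n']$. By Yang's theorem, Lemma~\ref{ext} and~\eqref{F2}, the terms of degrees $1$ and $2$ can be removed from all the $F_f$ at once. Suppose that we have reached
\[
F_f=\int f+\e^kG_f+O(\e^{k+1}),\qquad 3\le k\le N,
\]
where all terms of positive degree have densities in $\A'$ that are local in $f$. This locality is preserved by the transformations we use. Commutativity gives $D_fG_g=D_gG_f$.

Let $\Omega^r$ be the space of differential $r$-forms in the variables $R_i^{(m)}$, $m\ge0$, with coefficients in $\A'$, graded by $\deg dR_i^{(m)}=m$. A closed form of non-zero degree is exact, by Cartan's formula for the field $\sum mR_i^{(m)}\p/\p R_i^{(m)}$. We have
\[
D_fR_i^{(m)}=(R_i')^{m+1}\theta_{i,m}(f)+\text{terms with }\theta_{j,l}(f),\ l<m .
\]
This triangular system is invertible over $\A'$. Hence $\omega\mapsto\omega(D_{f_1},\dots,D_{f_r})$ identifies $\Omega^r$ with the alternating maps $\g^r\to\A'$ given by finite sums of products of the $\theta_{i,m}$. Since $[\p_x,D_f]=0$, the Lie derivative along $\p_x$ corresponds to applying $\p_x$ to the values.

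Write $G_f=\int\alpha(D_f)$ with $\alpha\in\Omega^1$ of degree $k-1$. Then $P=d\alpha(D_f,D_g)=D_f\alpha(D_g)-D_g\alpha(D_f)$ equals $\p_xQ$ for a unique $Q\in\A'$ of degree $k$. Explicitly,
\[
kQ=\sum_{i,m}mR_i^{(m)}\frac{\p Q}{\p R_i^{(m)}},\qquad
\frac{\p Q}{\p R_i^{(m)}}=\sum_{l\ge0}(-\p_x)^l\frac{\p P}{\p R_i^{(m+l+1)}} .
\]
So $Q=\gamma(D_f,D_g)$ for some $\gamma\in\Omega^2$ of degree $k-2$, and $d\alpha=\p_x\gamma$. Then $\p_xd\gamma=0$. The values of $d\gamma$ have positive degree, hence $d\gamma=0$. Since $k\ge3$, we obtain first $\gamma=d\xi$, and then $\alpha-\p_x\xi=d\psi$ with $\psi\in\A'$ of degree $k-1$. Thus $G_f=D_f\int\psi$, and the transformation with $K_{k-1}=\int\psi$ removes $G_f$. Induction on $k$ and the Baker--Campbell--Hausdorff formula finish the proof, because $H=F_{h_0}$.
\end{proof}

We turn to Theorem~\ref{thmB}. The idea is to regard a perturbation, expanded at a point, as a deformation of $n$ uncoupled KdV hierarchies. We first study such deformations.

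Consider fields $u_1,\dots,u_n$ with $\eta^{\alpha\beta}=\delta^{\alpha\beta}$, and give $u_i^{(m)}$ the \emph{weight} $m+2$ for $m\ge0$. The bracket lowers the weight by $3$. Undifferentiated fields now count as factors, and $\p^{[i]}$ acts on them too. Fix constants $\kappa_i\ne0$, and let $I_{i,m}=\int(u_i^m/m!+\cdots)$, $m\ge1$, be the commuting KdV integrals of weight $2m$, with
\[
I_{i,2}=\int\frac{u_i^2}2,\qquad I_{i,3}=\int\Bigl(\frac{u_i^3}6-\frac{\kappa_i}2(u_i')^2\Bigr).
\]
They contain only even degrees. For $m\ge2$ the linear part of the flow of $I_{i,m}$ is a non-zero multiple of $u_i^{(2m-3)}$. The flow of $I_{i,2}$ is $\p^{[i]}$.

For one field, the symbols of functionals of length $\ell$ form the ring $\C[e_2,\dots,e_\ell]$, where the $e_j$ are the elementary symmetric polynomials and $e_1=0$. Up to non-zero constants, the length-preserving parts of $\{\cdot,I_3\}$ and $\{\cdot,I_4\}$ multiply the symbol by the third and fifth power sums, that is, by
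\begin{equation}\label{mult}
e_3\qquad\text{and}\qquad e_5-e_2e_3 .
\end{equation}

\begin{lem}\label{cent}
A polynomial functional commuting with all $I_{i,2}$ is pure. If it also commutes with all $I_{i,3}$, it is a linear combination of the $I_{i,m}$, and so is determined by its part of degree~$0$.
\end{lem}
\begin{proof}
The operator $\p^{[i]}$ is injective on mixed functionals involving $u_i$. For a pure functional, subtract KdV integrals to remove the terms of length $\le2$. By~\eqref{mult}, the shortest remaining term must vanish.
\end{proof}

For a label $a=(i,m)$ put $|a|=m$.

\begin{dfn}
A \emph{hierarchy} is a family of pairwise commuting series $F_a=I_a+(\text{higher weights})$, $|a|\ge2$. Its part of \emph{level} $w$ consists of the components of weight $2|a|+w$. A \emph{cocycle} of level $w$ is a family $G_a$ of these weights with $\{G_a,I_b\}=\{G_b,I_a\}$.
\end{dfn}

If two hierarchies agree below level $w$, their difference at level $w$ is a cocycle. We use two operations on hierarchies. A \emph{relabelling} adds to each $F_a$ a linear combination of the $F_b$ with $|b|>|a|$. The second operation is the \emph{bilocal deformation} known for spin chains~\cite{BBL} and in quantum field theory~\cite{SZ}. It is related to Kodama's non-local normal form transformations~\cite{HK}, and our use of it to couple the fields is modelled on Zakharov's dressing of diagonal metrics~\cite{Za}.

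Choose densities $h_a$ of the $F_a$ by a fixed linear rule preserving weight and degree, and put $h_{i,0}=1$, $h_{i,1}=u_i$. Let $\p_{t_c}$ be the flow of $F_c$, and define $J_{ac}$, without constant term, by $\p_{t_c}h_a=\p_xJ_{ac}$.

\begin{lem}\label{biloc}
Let $w=2(|a|+|b|-2)>0$. The equations
\begin{equation}\label{flow}
\frac{dF_c}{d\tau}=\int(h_aJ_{bc}-h_bJ_{ac})
\end{equation}
define a flow on the set of hierarchies, for all $\tau\in\C$, which preserves evenness. It fixes the levels below $w$, and adds to level $w$ the right-hand side evaluated at $(I_c)$, multiplied by $\tau$.
\end{lem}
\begin{proof}
Extend the right-hand side to non-commuting families by fixing a homogeneous left inverse of $\p_x$, and solve in powers of $\tau$. The coefficient of $\tau^l$ has level at least $lw$, so every level is polynomial in $\tau$. For a commuting family $\p_{t_c}J_{ad}=\p_{t_d}J_{ac}$, since both sides have the same $x$-derivative. Therefore
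\[
\frac d{d\tau}\{F_d,F_c\}=\p_{t_c}\frac{dF_d}{d\tau}-\p_{t_d}\frac{dF_c}{d\tau}=\int\p_x(J_{ac}J_{bd}-J_{ad}J_{bc})=0 .
\]
The same computation shows that commutativity modulo $\tau^l$ implies commutativity modulo $\tau^{l+1}$.
\end{proof}

Next we follow the dispersion relations of a hierarchy. Give $p$ weight $1$. The matrices $S_a(u,p)$ of the $F_a$ commute, and $S_{i,2}$ equals the matrix unit $E_{ii}$ plus terms of positive weight. Let $\Pi=E_{ii}+\cdots$ be its spectral projector of rank one, and let $r(p)$ be the $i$-th column of $\Pi$ divided by $\sqrt{\Pi_{ii}}$. Since $\Pi(p)^T=\Pi(-p)$, we have
\[
S_ar=\Lambda_i^a\,r,\qquad r(-p)^Tr(p)=1,\qquad\Lambda_i^a:=\operatorname{tr}(\Pi S_a),
\]
and $\Lambda_i^a$ is even in $p$. Put $V_i^a=\p_p(p\Lambda_i^a)$, and $\Lambda_i^a=0$ for $|a|\le1$. A superscript $0$ denotes the part of degree $0$, $\nabla$ is the gradient in $u$, and $M_a$ is the Hessian of $h_a^0$.

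\begin{lem}\label{disp}
{\rm(a)} For $w\ge1$, the part of weight $w+2$ of $\Lambda_i^{(i,3)}$ is that of the entry $(S_{i,3})_{ii}$, plus a polynomial expression in the levels below $w$.

{\rm(b)} We have
\begin{equation}\label{eik}
(V_i^c-M_c)\nabla\Lambda_i^d=(V_i^d-M_d)\nabla\Lambda_i^c .
\end{equation}

{\rm(c)} Along the flow~\eqref{flow},
\begin{equation}\label{dLambda}
\frac{d\Lambda_i^c}{d\tau}=\Lambda_i^aJ_{bc}^0+h_a^0\bigl(\Lambda_i^bV_i^c+\nabla h_b^0\cdot\nabla\Lambda_i^c\bigr)-(a\leftrightarrow b).
\end{equation}
\end{lem}
\noindent Relation~\eqref{eik} expresses the compatibility of the eikonal equations of two flows, cf.~\cite{Ka}.
\begin{proof}
(a) Level $w$ enters $\Pi$ first in weight $w$, and there only off the diagonal. The leading part of $S_{i,3}$ is the diagonal matrix $(u_i+\kappa_ip^2)E_{ii}$, of weight $2$. The claim follows.

For (b) and (c), substitute $u+\xi_1r(p)e^{px}+\xi_2r(q)e^{qx}$, with $u$ constant, into a density $P$. Let $P^1(p)$ and $P^2(p,q)$ be the coefficients of $\xi_1e^{px}$ and $\xi_1\xi_2e^{(p+q)x}$. Then $\langle P\rangle:=P^2(p,-p)=r(-p)^TS\,r(p)$, where $S$ is the matrix of $\int P$. In particular $\langle h_a\rangle=\Lambda_i^a$. Let $Y_c=\delta F_c/\delta u$. As $\int Y_c=\nabla F_c$, first order perturbation theory of eigenvalues gives $\langle Y_c\rangle=\nabla\Lambda_i^c$. Applying the chain rule to $\p_{t_c}u=\p_xY_c$, we find $(\p_{t_c}P)^1=p\Lambda_i^c(p)P^1$ and
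\[
(\p_{t_c}P)^2=\bigl(p\Lambda_i^c(p)+q\Lambda_i^c(q)\bigr)P^2+(p+q)\,l_P(p+q)\cdot Y_c^2 .
\]
Here $l_P$ is the symbol of the linearization of $P$, so $l_P(0)=\nabla P^0$. Hence
\begin{equation}\label{limit}
\frac{(\p_{t_c}P)^2}{p+q}\bigg|_{q=-p}=V_i^c\langle P\rangle+\nabla P^0\cdot\nabla\Lambda_i^c .
\end{equation}
Applied to the identity $\p_{t_c}Y_d=\p_{t_d}Y_c$, this gives (b). For $P=h_b$ the left-hand side of~\eqref{limit} is $\langle J_{bc}\rangle$, and also $J_{bc}^1=\Lambda_i^ch_b^1$. In $d\Lambda_i^c/d\tau=\langle h_aJ_{bc}-h_bJ_{ac}\rangle$ the products of first order terms therefore cancel, and (c) remains.
\end{proof}

For a cocycle $G$ of level $w$, let $Z_i(u_i,p)$ be the $(i,i)$ entry of the matrix $S$ of $G_{i,3}$, taken at $u_j=0$ for $j\ne i$. It is a polynomial of weight $w+2$. The coefficients of the monomials $u_i^lp^k$ in $Z_i$, for $k\in\Delta$, $2l+k=w+2$ and $1\le i\le n$, will be called the \emph{parameters} of $G$.

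\begin{prp}\label{key}
Let $w\ge1$.

{\rm(a)} By bilocal deformations and relabellings that fix the levels below $w$, one can change level $w$ of any hierarchy by a cocycle with arbitrary parameters and no terms of degree $0$.

{\rm(b)} If a cocycle $G$ of level $w$ has zero parameters and no terms of degree $\le2$, then $G_a=\{K,I_a\}$, where $K$ has weight $w+3$ and no terms of degree $\le1$.
\end{prp}
\begin{proof}
(a) For odd $w$ there are no parameters. Let $w=2r$, and use~\eqref{flow} with $a,b$ belonging to the same field $u=u_i$. The resulting cocycle involves only this field. It depends linearly on
\[
\beta(y,z)=h_a^0(y)h_b^0(z)-h_b^0(y)h_a^0(z),
\]
computed for KdV. By composing flows we obtain any antisymmetric $\beta$ that is homogeneous of degree $r+2$.

Put $\zeta=3\kappa p^2$. For $I_3$ we have $\Lambda=u+\zeta/3$ and $V=u+\zeta$. By~\eqref{eik}, the KdV integral with leading density $f$ has dispersion relation
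\[
Tf=\sum_{l\ge0}\gamma_l\,\zeta^lf^{(l+2)}(u),\qquad\gamma_l=\frac1{(2l+1)!!}.
\]
Let $T$ act on the variable $y$. Since $J^0_{b3}=\int_0^uz\,dh_b^0(z)$, the right-hand side of~\eqref{dLambda} for $I_3$ equals
\[
T\Bigl[-\int_0^u\beta(y,z)\,dz-\zeta\beta(y,u)\Bigr]+\beta_z(u,u).
\]
The density of degree $0$ changes by $-\int_0^u\beta(u,z)\,dz$. After the relabelling that cancels the terms of degree $0$ at level $w$, we are left with
\[
Z=T\Bigl[\int_u^y\beta(y,z)\,dz-\zeta\beta(y,u)\Bigr]+\beta_z(u,u).
\]
For $\beta=y^{r+2}-z^{r+2}$ this is $-\frac13(r+2)(r+1)u^r\zeta+O(\zeta^2)$. For $\beta=(y+z)^{r+2-m}(y-z)^m/m!$, with $m$ odd and $3\le m\le r+2$, it is
\[
(\gamma_{m-1}-\gamma_{m-2})(2u)^{r+2-m}\zeta^{m-1}+O(\zeta^m).
\]
The leading powers of $p$ run exactly over the $k\in\Delta$ with $k\le w+2$. This proves (a).

(b) Split $G$ according to the set $\Theta$ of fields occurring in a monomial. The KdV flows preserve this splitting, so we treat each $\Theta$ separately.

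Let $|\Theta|\ge2$. The functionals in question form a free module over $\C[\p^{[i]}:i\in\Theta]/(\sum\p^{[i]})$, and $\p^{[j]}G_{i,2}=\p^{[i]}G_{j,2}$. Fix distinct $i,j\in\Theta$. We claim that $G_{i,2}=\p^{[i]}K$ for some $K$. If $|\Theta|\ge3$, this holds because $\p^{[i]}$ and $\p^{[j]}$ are coprime. If $\Theta=\{i,j\}$, the cokernel of $\p^{[i]}$ is the tensor product of the spaces of functionals of $u_i$ and of $u_j$. Since $\{G_{i,2},I_b\}=\p^{[i]}G_b$, all flows kill the class of $G_{i,2}$ in this cokernel. By Lemma~\ref{cent} the class is a combination of the $I_{i,m}\otimes I_{j,l}$. It has no part of degree $0$, so it vanishes, which proves the claim. Now $\p^{[i]}(G_b-\{K,I_b\})=0$, and hence $G_b=\{K,I_b\}$ for all $b$.

Let $\Theta=\{i\}$. For $j\ne i$ the functional $G_{j,m}$ commutes with $I_{i,3}$, so it vanishes by Lemma~\ref{cent}. We may thus drop the index $i$. We use the resonance argument of Zakharov and Schulman~\cite{ZS}; a similar elimination by length is used in~\cite{HI}. Let $\mathcal Z$ be the space of functionals $P$ of weight $w+6$ such that $\{P,I_4\}=\{Q,I_3\}$ for some $Q$. It contains $G_3$, and it contains the image $\mathcal B$ of $\{\cdot,I_3\}$ in this weight.

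Suppose that the shortest term of $P\in\mathcal Z$ has length $\ell\ge5$. Subtracting a KdV integral, we may assume that $Q$ has no quadratic term. By~\eqref{mult}, $Q$ then has no terms of length below $\ell$, and $e_3$ divides the product of $e_5-e_2e_3$ with the symbol of the shortest term of $P$. So $e_3$ divides that symbol. In every length $\ge3$, multiples of $e_3$ can be removed modulo $\mathcal B$ and longer terms. Hence $\dim\mathcal Z/\mathcal B$ is at most the number of monomials of the appropriate degree in $\C[e_2]$ for $\ell=2,3$, and in $\C[e_2,e_4]$ for $\ell=4$. This number is $0$ for odd $w$. For $w=2r$ it is
\[
1+1+\#\{(s,t)\in\mathbb Z_{\ge0}^2:s+2t=r-1\}=2+\lfloor(r+1)/2\rfloor .
\]
For $w=2r$, send $P$ to the coefficients of $p^k$ in its matrix $S$, for $k\in\{0\}\cup\Delta$, $k\le w+2$. There are exactly $2+\lfloor(r+1)/2\rfloor$ of them. This linear map kills $\mathcal B$, by invariance of the dispersion relation. It is surjective on $\mathcal Z$, by (a) and because $I_{r+3}\in\mathcal Z$. So its kernel in $\mathcal Z$ is $\mathcal B$. For either parity of $w$ we conclude that $G_3=\{K,I_3\}$. Then $G_m-\{K,I_m\}$ commutes with $I_3$ and vanishes by Lemma~\ref{cent}.

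Finally, add up the functionals $K$ for all $\Theta$. The terms of degree $\le1$ of the sum commute with all $I_{i,2}$, so they are pure. Pure functionals of degree $1$ vanish, and those of degree $0$ are removed by subtracting KdV integrals.
\end{proof}

We return to the system~\eqref{hydro}. Rescale the $R_i$ by constants so that $\eta_i(0)=1$. For $\rho\in U$ choose orthonormal affine coordinates $u_i$ in the $v$-space with $u_i=\eta_i(\rho)^{1/2}(R_i-\rho_i)+\cdots$. For $m\ge2$ let $f_{i,m}\in\g$ vanish at $\rho$ together with its gradient, and have the Darboux data
\[
\mu_i=\frac{\bigl(\eta_i(\rho)^{1/2}(R_i-\rho_i)\bigr)^{m-2}}{(m-2)!},\qquad\mu_j=0\quad(j\ne i)
\]
on the coordinate lines through $\rho$. By~\eqref{tsarev}, $f_{i,m}=u_i^m/m!+O(u^{m+1})$. The Taylor series at $\rho$ of any $f\in\g$ is an affine function plus an infinite linear combination of the $f_a$. All these objects, including the coefficients of the combination, are holomorphic in $\rho$. Unless stated otherwise we take $\rho=0$.

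Call a hierarchy \emph{adapted} if $h_a^0=f_a$ for all $|a|\ge2$. An adapted hierarchy defines by linearity extensions $F_f$, their dispersion relations $\Lambda_i^f$, and a formal integrable perturbation $H=F_{h_0}$. The next lemma gives a converse.

\begin{lem}\label{lead}
Let $H$ be prepared and integrable, with $C_i(\rho_i)\ne0$ for all $i$. The expansions of the $F_{f_a}$ at $\rho$ form an adapted hierarchy, with $\kappa_i=2C_i(\rho_i)\eta_i(\rho)^{-1/2}$.
\end{lem}
\begin{proof}
A functional of degree $k\ge2$ has weight at least $k+4$. Together with~\eqref{F2}, this shows that the leading part of $F_{f_a}$ is $I_a$ for $|a|=2,3$. For any $a$ the leading part commutes with these. By Lemma~\ref{cent} it is determined by its terms of degree $0$, so it is $I_a$.
\end{proof}

\begin{lem}\label{match}
If a hierarchy satisfies $h_a^0=f_a$ in levels $\le w$, where $w\ge0$, then a convergent sequence of bilocal deformations and relabellings makes it adapted without changing these levels.
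\end{lem}
\begin{proof}
Let $2r>w$ be the first level of disagreement, and let $\varphi_a$ be the part of $f_a-h_a^0$ at this level. The Hessians commute within each of the two families. Hence
\[
[\operatorname{Hess}\varphi_a,N_b]=[\operatorname{Hess}\varphi_b,N_a],\qquad N_{i,m}=\frac{u_i^{m-2}}{(m-2)!}E_{ii}.
\]
For $|a|=|b|=2$ this gives $\p_{u_i}\p_{u_j}(\varphi_{i,2}+\varphi_{j,2})=0$ and $\p_{u_i}\p_{u_j}\varphi_{l,2}=0$, whenever $i\ne j$ and $l\ne i,j$. So the only mixed monomials in the $\varphi_{l,2}$ are of the form $u_i^su_j^t$ with $s+t=r+2$. Such a monomial occurs only in $\varphi_{i,2}$ and $\varphi_{j,2}$, with opposite coefficients. The flow~\eqref{flow} with $a=(i,s)$, $b=(j,t)$ produces exactly these terms, so we can remove them.

After that, the displayed relation with $a=(i,2)$ shows that every $\varphi_b$ has a diagonal Hessian. Thus $\varphi_b$ is a combination of the $u_j^{|b|+r}$, and a relabelling removes it. Continue by induction on $r$.
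\end{proof}

\begin{lem}\label{axis}
Consider adapted hierarchies, and let $\Lambda_i=\Lambda_i^{h_0}$.

{\rm(a)} Suppose that two of them agree below level $w\ge1$, and differ at level $w$ by $G$. On $\Gamma_i$, with $R_i$ of weight $2$, their $\Lambda_i$ differ by $\lambda_{i,i}(0)Z_i(R_i,p)$ plus terms of weight $>w+2$.

{\rm(b)} Let $k\ge2$, and suppose that $\Lambda_{i,l}\in\OO$ for all $l<k$. Then $\Lambda^f_{i,k}-\Lambda_{i,k}\,\p_i\mu_i^f/\lambda_{i,i}$ is local in $f$ with coefficients in $\OO$. If in addition $\Lambda_{i,k}|_{\Gamma_i}$ is holomorphic on $\Gamma_i$, then $\Lambda_{i,k}\in\OO$.
\end{lem}
\begin{proof}
Put $V_i=V_i^{h_0}$. In Riemann invariants \eqref{eik} reads
\begin{equation}\label{eikR}
(V_i-\lambda_j)\,\p_j\Lambda_i^f=(V_i^f-\mu_j^f)\,\p_j\Lambda_i,\qquad1\le j\le n .
\end{equation}

(a) Take $j=i$, $f=f_{i,3}$, and put $\nu=\lambda_{i,i}(0)$. On $\Gamma_i$ we have $\Lambda_i^f=R_i+\kappa_ip^2+\cdots$, and then $\Lambda_i=\lambda_i(0)+\nu(R_i+\kappa_ip^2)+\cdots$ by~\eqref{eikR}. Let $(X,X^f)$ be the part of lowest weight of the pair of differences of $(\Lambda_i,\Lambda_i^f)$. It vanishes at $p=0$. Subtracting the two copies of~\eqref{eikR}, we find that $W=X-\nu X^f$ satisfies $\p_p(pW)=3\kappa_ip^2\p_iW$. Looking at the lowest power of $p$ gives $W=0$. Now apply Lemma~\ref{disp}(a).

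(b) The coefficient of $p^k$ in~\eqref{eikR} for $j=i$ is
\[
\sum_{l=1}^k(l+1)\bigl(\Lambda_{i,l}\,\p_i\Lambda^f_{i,k-l}-\Lambda^f_{i,l}\,\p_i\Lambda_{i,k-l}\bigr)=0,
\]
and the first claim follows by induction. Substitute the result into the coefficient of $p^k$ in~\eqref{eikR} for $j\ne i$. We obtain an identity that is local in $f$, in which $\p_j\Lambda_{i,k}$ is multiplied by $(\lambda_i-\lambda_j)\theta_{i,1}/\lambda_{i,i}-\theta_{i,0}+\theta_{j,0}$. The coefficient of $\theta_{j,0}$ thus gives
\[
\p_j\Lambda_{i,k}=\alpha_j\Lambda_{i,k}+\beta_j,\qquad\alpha_j,\beta_j\in\OO .
\]
Integrating these linear equations from $\Gamma_i$, one variable at a time, proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Part I. \emph{Uniqueness.} Take two prepared integrable perturbations satisfying~\eqref{data}. They have the same $C_i$. By Lemma~\ref{lead} and~\eqref{F2} they give adapted hierarchies that agree at level $0$ and in degrees $\le2$. At the first level where they differ, the difference is a cocycle whose parameters vanish by Lemma~\ref{axis}(a). By Proposition~\ref{key}(b), an element of $\G$ removes it. This leaves the dispersion relations unchanged, so we can continue. In the limit the two perturbations are related by a formal element of $\G$, and hence have the same normal form. As $L$ is holomorphic, each of them is holomorphically equivalent to this normal form.

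\emph{Formal existence.} Start from $(I_a)$ with $\kappa_i=\sigma_{i,2}(0)/\lambda_{i,i}(0)$, and make it adapted by Lemma~\ref{match}. Then the equalities $\Lambda_{i,k}p^k|_{\Gamma_i}=\sigma_{i,k}p^k$, $k\in\Delta$, hold in weight $2$. Suppose that they hold in weights below $w+2$. Apply Proposition~\ref{key}(a) at level $w$, followed by Lemma~\ref{match}. By Lemma~\ref{axis}(a), a suitable choice of the parameters makes them hold in weight $w+2$ as well. The process converges level by level to an even formal integrable perturbation $H$ satisfying~\eqref{data}.

\emph{Convergence.} Make $H$ prepared. By~\eqref{data} its functions $C_i$ are holomorphic and have no zeros. We show that its normal form is holomorphic on $U$. By Lemma~\ref{ext} this will finish Part I.

Let the base point $\rho$ be a formal variable, and regard $\OO\subset\hO$ as rings of functions of $\rho$. The $f_a$ are power series in $\rho$ with coefficients in $\g$. Expanding the $F_{f_a}$ at $\rho$, we get a commuting family $F_a$ of series in the $u_i^{(m)}$ with coefficients in $\hO$. Its terms of degree $\le2$ have coefficients in $\OO$, and the $\kappa_i(\rho)$ are units of $\OO$. The substitution $u_i\mapsto\kappa_iu_i$ turns the KdV flows into unit multiples of those with $\kappa_i=1$. After it, the proofs of Lemma~\ref{cent} and Proposition~\ref{key}(b) are linear algebra over $\C$. Both statements therefore hold with coefficients in any $\OO$-module. In particular the proof of Lemma~\ref{lead} applies, and $(F_a)$ is a hierarchy over $\hO$ whose level $0$ is defined over $\OO$.

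Suppose that, after a transformation from $\G$ with coefficients in $\hO[[u]]$, all levels below $w$ are defined over $\OO$. Then level $w$, reduced modulo $\OO$, is a cocycle $G$ with coefficients in $\hO/\OO$ and no terms of degree $\le2$. We claim that its parameters vanish.

Let $f=f_{i,3}$. By Lemma~\ref{disp}(a), the value of $\Lambda^f_{i,k}$ at $u=0$ lies in $\OO$ for $k<w+2$. At $u=0$ we have $R=\rho$ and $\p_i\mu_i^f=\eta_i(\rho)^{1/2}$. By induction on $k$, the first part of Lemma~\ref{axis}(b) gives $\Lambda_{i,k}\in\OO$ for $k<w+2$. If $w+2\in\Delta$, then the second part and~\eqref{data} give this for $k=w+2$ too. By the first part again, the expansion of $\Lambda^f_{i,k}$ lies in $\OO[[u]]$ for all $k\in\Delta$, $k\le w+2$. The claim now follows from Lemma~\ref{disp}(a).

By Proposition~\ref{key}(b), $G_a=\{K,I_a\}$. A lift of $K$ to $\hO$ generates a transformation that makes level $w$ defined over $\OO$. In the limit, the expansion of $H$ at $\rho$ is $\G$-equivalent to a series with coefficients in $\OO[[u]]$. Since $L$ is a differential operator with holomorphic coefficients, passing to the normal form commutes with expansion at $\rho$ and preserves $\OO[[u]]$. So every coefficient $\phi(R)\in\hO$ of the normal form of $H$ has its expansion at $\rho$ in $\OO[[u]]$. The constant term of that expansion is $\phi(\rho)$, whence $\phi\in\OO$. Part I is proved.

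Part II. Carry out the formal construction above for some data~\eqref{data}. Then repeat the same sequence of operations, with the same constants, starting from $s_i\kappa_i$ in place of $\kappa_i$, where $s\in\C^n$. The terms of degree $0$ evolve independently of the others, so the result $H(s)$ is again a formal integrable perturbation of $H_0$. Its term of degree $k$ is a homogeneous polynomial of degree $k/2$ in $s$, and the same is true for its normal form.

For KdV the $\Lambda_i^a$ depend on $\kappa$ and $p$ only through $\kappa_ip^2$. Equations~\eqref{dLambda} and relabellings are invariant under rescaling of $p$. Hence the $i$-th dispersion relation of $H(s)$ is $\Lambda_i(R,\sqrt{s_i}\,p)$. By the convergence argument, the normal form of $H(s)$ is holomorphic when all $s_i\ne0$. By polynomial interpolation it is holomorphic for every $s$. Its second order functions are $s_iC_i$. Taking $s_i\in\{0,1\}$, we realize every collection $(C_i)$ allowed in Part II. By~\eqref{yang}, two $O(\e^2)$-integrable perturbations with the same $C_i$ are equivalent modulo $\e^3$. This completes the proof.
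\end{proof}

\section{Examples}\label{sect4}
In this section $n=1$, $H_0=\int u^3/6$, $U=\C$, and $u_m=\p_x^mu$.

We first recall why Theorem~\ref{thmA} has no converse, cf.~\cite{LZ,DGK}. Formula~\eqref{triang} remains valid for negative powers of $u_1$. It shows that $D$ maps the functionals of degree $k-1$ with densities in $\A'$ onto those of degree $k$, for every $k\ge3$. Together with~\eqref{yang}, this implies that every scalar perturbation is quasi-trivial. Now consider
\[
H=\int\Bigl(\frac{u^3}6-\frac{\e^2}2u_1^2+\e^6u_3^2\Bigr),\qquad\Lambda=u+p^2-2p^6 .
\]
It has the same data~\eqref{data} as KdV but a different $\Lambda$. By Theorem~\ref{thmB} it is not integrable.

The second example is constructed from its quasi-triviality transformation.

\begin{proof}[Proof of Theorem~\ref{thmC}]
For $P\in\A'=\OO[u_1^{\pm1},u_2,\dots]$, let $\res P\in\OO[u_2^{\pm1},u_3,\dots]$ be the residue at $x=0$ of $P$ evaluated on the series $u+W(x)$, where $W=\sum_{m\ge2}u_mx^m/m!$. The residue kills total derivatives and differential polynomials.

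A monomial $\prod_{m\ge1}u_m^{n_m}$ has length $\ell=\sum n_m$ and degree $k=\sum mn_m$. Call it \emph{positive} if $3\ell-k=\sum(3-m)n_m>0$. A positive monomial with $n_1\le0$ must have $n_2>0$. For $j\ge1$ and $Q$ free of $u_1$, the integration by parts
\[
\int Q\,u_2u_1^{-j-1}=\frac1j\int u_1^{-j}\p_xQ
\]
lowers the order of the pole, keeps the degree, and does not lower the length. Hence, if all monomials of $P\in\A'$ are positive, then
\begin{equation}\label{reduce}
\int P=\int\frac{u_2}{u_1}\res P+\int P_+,
\end{equation}
where $P_+$ is a differential polynomial with positive monomials.

The derivation $D_f-f''\p_x$ kills $u$, sends $u_1$ to $f'''u_1^2$, and sends $u_2$ to a multiple of $u_1$. It follows from~\eqref{reduce} that, for such $P$,
\begin{equation}\label{resD}
\res D_fP=\sum_{m\ge1}f^{(m+2)}(u)\,X_m\res P,
\end{equation}
where the $\OO$-linear derivations $X_m$ are defined by $X_mW=W^mW'/m!$. To straighten them, put $W=u_2z^2/2$ and solve for $x=z+\sum_{l\ge2}b_lz^l$. Then
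\begin{equation}\label{straight}
\C[u_2^{\pm1},u_3,u_4,\dots]=\C[u_2^{\pm1},b_2,b_3,\dots],\qquad X_m=-\frac{(u_2/2)^m}{m!}\frac{\p}{\p b_{2m}},
\end{equation}
because $X_m$ fixes $u_2$ and changes the inverse function $x(W)$ by $-W^m/m!$.

We now construct $K=\sum_{N\ge1}K^{(N)}$ such that $F_f=\exp\{\cdot,K\}\int f$ has polynomial densities for every $f$. The density of $K^{(N)}$ will lie in $\C[u_1^{\pm1},u_2,\dots]$ and have degree $2qN-1$ and length $(q-3)N+2$. Give $f^{(m)}$ the length $-m$. Then $\p_x$ and $\res$ preserve the length, and the bracket lowers it by $2$. For any $K$ of this form, $F_f$ has terms only in degrees $2qN$. For $N\ge1$ this term is $G_f=\int\sum_{m\ge0}f^{(m+2)}P_m$, where $P_m$ has constant coefficients and length $(q-3)N+m+2$. Its monomials are positive, since
\[
3\ell-k=(q-9)N+3m+6>0 .
\]
By~\eqref{reduce} it suffices to arrange that $\res G_f=0$.

Take $K^{(1)}=-\frac1{3q-2}\int u_2^q/u_1$. Its residue is a multiple of $u_2^{q-1}$, so $G_f=-D_fK^{(1)}$ has zero residue by~\eqref{resD}. For $f=u^3/6$ a direct computation gives $G_f=\int u_2^q$.

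Suppose that $K^{(1)},\dots,K^{(N-1)}$ make all terms of degree below $2qN$ polynomial, and let $G_f$ be the next term. Write $\res G_f=\sum_{m\ge0}f^{(m+2)}\chi_m$, a finite sum with $\chi_m$ in the ring~\eqref{straight}. Since $\int u^2/2$ is central, $\chi_0=0$. The $F_f$ commute, so $D_fG_g-D_gG_f$ has a polynomial density. By~\eqref{resD} this gives $X_l\chi_m=X_m\chi_l$ for all $l,m\ge1$. By~\eqref{straight} and the polynomial Poincar\'e lemma, there is $\chi$ in the same ring with $X_m\chi=\chi_m$ for all $m\ge1$.

The residue lowers the degree by $1$, while $X_m$ raises the degree by $1$ and the length by $m$. So we can take $\chi$ of degree $2qN-2$ and length $(q-3)N+2$. Its monomials satisfy $3\ell-k=(q-9)N+8>0$, and therefore contain no negative powers of $u_2$. Thus $K^{(N)}=\int u_2\chi/u_1$ has the required form. Adding it to $K$ replaces $G_f$ by $G_f-D_fK^{(N)}$, whose residue is zero. This completes the construction, and $H=F_{u^3/6}$ is integrable.

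Positive monomials of degree at least $2q$ have length greater than $2$, so they do not contribute to $S$. Hence $\Lambda=u$. The operator $\p/\p u$ is a derivation of the bracket and kills $K$, so $\p H/\p u=F_{u^2/2}=\int u^2/2$.

Finally, suppose that $H$ is obtained from $H_0$ by a polynomial transformation~\eqref{can}. Functionals of degree $0$ commute with $H_0$, so we may assume that its generator has no term of degree $0$. Lemma~\ref{left} then forces $\int u_2^q\in D\F_{2q-1}$. But by~\eqref{triang}, the leading reduced monomial of a non-zero element of $D\F_{2q-1}$ contains $u_1$. Hence $H$ is non-trivial.
\end{proof}

\end{document}
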